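\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Solving Linear Systems in Fewer Passes Than Conjugate Gradient Requires Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Ax=b$ be an $n\times n$ linear system in which all but $k$ singular values are within a constant factor of the smallest one. Conjugate gradient solves it in about $k$ passes over $A$, while randomized methods need only $O(\log n)$. We prove that this gap is inherent. Every deterministic streaming algorithm with up to $\Theta(n^2/k^8)$ bits of memory needs $\Omega(k)$ passes, even for constant accuracy. More generally, suppose that the rows are split into $p$ blocks, which the algorithm reads in an adaptively chosen order and processes in an arbitrary way. Then, over a wide range of memory sizes, the deterministic pass complexity is
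\[
\tilde\Theta\big(\min\{k,\sqrt p\}\big).
\]
The lower bound is unconditional, and does not restrict the algorithm to linear queries or to the span of its past iterates.

Our hard instance hides a chain of $k$ rank-one links in Gaussian noise. We plant each link only after seeing which blocks the algorithm has read, and use a transportation inequality to show that this delay changes the input distribution by a small relative entropy. The same argument bounds from below the failure probability of any randomized solver that beats conjugate gradient.
\end{abstract}

\tableofcontents

\section{Introduction}

The cost of an iterative linear solver is governed by the number of times it goes through the matrix. For the Conjugate Gradient (CG) method \cite{hs52}, this number depends on the whole spectrum. If $A$ has $k$ singular values larger than a constant times the smallest one, then CG on the normal equations needs $k+O(\log 1/\epsilon)$ passes in exact arithmetic \cite{al86}. Such spectra arise whenever low-dimensional structure is combined with regularization.

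Derezi\'nski and Yang \cite{dy24} showed that the factor $k$ can be avoided. Their stochastic solver runs in time $\tilde O(n^2+nk^{\omega-1})$, where $\omega$ is the matrix multiplication exponent, and later work reduced this to $\tilde O(n^2+k^\omega)$ \cite{dmy25,ds25}. All of these methods are randomized, and so are the low-rank preconditioners that preceded them \cite{hmt11,mm15}. The paper \cite{dy24} opens by asking what randomization buys for general linear systems, and notes that it is not understood when stochastic solvers beat deterministic ones.

A faster randomized algorithm answers only half of this question, because it is compared with the deterministic methods that we happen to know. The other half needs a lower bound. The available ones let the algorithm see $A$ only through an oracle, such as matrix-vector products or gradients. But the solvers above read the entries of $A$ directly, and a deterministic solver may do the same. It could factor a block of rows, keep its dominant directions, hash its entries, or greedily choose which block to read next. This leads to the question that we study:
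\begin{quote}
Can a deterministic algorithm with direct access to the entries of $A$ solve a system with $k$ large singular values in $o(k)$ passes?
\end{quote}
One pass is enough if the algorithm stores the entire matrix. We show that the answer is no as soon as its memory is smaller than that by a $\mathrm{poly}(k)$ factor.

\begin{table}[ht]
\centering
\begin{tabular}{r||c|c|c}
Algorithms & Memory $S$ (bits) & Passes & Reference\\
\hline\hline
Deterministic, streaming & $\tilde O(nk^2)\le S\le cn^2/k^8$ & $\Theta(k)$ & Cor.~\ref{c:stream}\\
Deterministic, $p$ blocks & $\tilde O(nk^5)\le S\le cn^2/(k^6p)$ & $\tilde\Theta(\min\{k,\sqrt p\})$ & Cor.~\ref{c:block}\\
Randomized, either model & $\tilde O(nk)$ & $O(\log n)$ & Thm.~\ref{t:upper}
\end{tabular}
\caption{Passes needed for constant accuracy on systems with $k$ large singular values. Here $c>0$ is an absolute constant, and $\tilde O$, $\tilde\Theta$ hide $\mathrm{polylog}(n)$ factors.}
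\end{table}

\subsection{Main Results}

We begin with the streaming model, in which the rows of $A$ arrive in order in each pass.

\begin{theorem}[Streaming, simplified Corollary~\ref{c:stream}]
Let $n\le S\le cn^2/k^8$. Every deterministic streaming algorithm with $S$ bits of memory that finds $\tilde x$ with $\|A\tilde x-b\|\le\|b\|/100$ for all systems with $k$ large singular values makes more than $k/32$ passes.
\end{theorem}

Thus CG is optimal among deterministic algorithms up to a constant factor. For example, when $k=n^{0.01}$, a deterministic solver with $n^{1.9}$ bits of memory needs $\Omega(n^{0.01})$ passes, while a randomized one with $\tilde O(n^{1.01})$ bits needs $O(\log n)$.

\paragraph{Adaptive block access.}
The lower bound does not come from the fixed order of the stream. Split the rows into $p$ blocks. We let the algorithm choose the next block adaptively, and give it unlimited time and workspace for processing that block. Only the state carried from one read to the next is limited. Reading $p$ blocks counts as one pass. This model includes block Kaczmarz methods on a fixed partition with any selection rule computed from the state. It also includes distributed protocols in which $p$ servers hold one block each and send messages of bounded length.

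\begin{theorem}[Block access, simplified Corollary~\ref{c:block}]
With $\tilde O(nk^5)\le S\le cn^2/(k^6p)$ bits of state, the deterministic pass complexity of solving a system with $k$ large singular values is $\tilde\Theta(\min\{k,\sqrt p\})$.
\end{theorem}

\paragraph{Failure probability.}
Randomized solvers fail with small but positive probability. We show that this cannot be avoided, and determine the logarithm of the best failure probability up to factors polynomial in $k$ and $\log n$.

\begin{theorem}[Failure probability, simplified Theorems~\ref{t:lower} and \ref{t:upper}]
A randomized streaming solver with $n\le S\le cn^2/k^8$ bits and at most $k/32$ passes fails on some input with probability at least $\exp(-O(k^7S/n))$. For $S\ge\tilde O(nk)$, failure probability $\exp(-\tilde\Omega(S/n))$ is attainable in $O(\log n)$ passes.
\end{theorem}

\paragraph{What we do not prove.}
Our bounds count reads under a memory constraint. They are not running time bounds for a machine that keeps all of $A$ in memory. In particular, we do not settle whether the $\tilde O(n^2)$ time of \cite{dy24} can be achieved deterministically on such a machine. We also do not determine the exact streaming memory at which $o(k)$ passes become possible. We place it between $n^2/k^8$ and $\tilde O(n^2/k^2+nk^5)$.

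\subsection{Our Techniques}

Lower bounds for iterative methods use a chain of hidden directions $v_1,v_2,\dots$, of which each pass reveals only a few. In an oracle model, the adversary picks each direction orthogonal to the queries made so far. An algorithm that reads entries makes no queries to be orthogonal to, and we have to overcome three obstacles.

\textbf{1. Hiding the chain.}
The links of the chain must have strength $\Omega(k)$, since otherwise the system is too well conditioned to be hard. A link this strong can be found in one step by an algorithm that sees it whole. We therefore spread each link over $\Omega(k^2)$ blocks, in such a way that its part in any one block, taken alone, is distributed exactly as Gaussian noise. Different blocks are tied together only through the hidden vectors. The resulting matrix is not normal, and we show that it still has no small singular values and that its solution reaches the far end of the chain.

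\textbf{2. Planting a link after the block has been read.}
The past states of the algorithm confine each block to an arbitrary set, of which we know only the Gaussian measure. We need to place a link inside this set. The price is a relative entropy taken in the reverse of the usual direction, which in general can be infinite. We control it by leaving some noise in the link and applying Talagrand's transportation inequality. The link uses a random one of many row directions, so the price is a small fraction of what the algorithm knows about the block.

\textbf{3. Adaptivity.}
We cut the execution into epochs of $p/8$ reads, and put each new link into blocks that were not read in the last two epochs. In this \emph{lazy} experiment, the output is independent of the second half of the chain. The lazy experiment is far from the true input distribution in total variation, as it must be, since randomized solvers succeed. However, the relative entropy between the two is much smaller than $n/k$, while the true distribution produces a valid input except with probability $e^{-\Omega(n/k)}$. So the algorithm errs on some valid input.

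\subsection{Background and Related Work}

\textbf{Oracle lower bounds.}
Chain constructions go back to Nemirovski and Yudin \cite{ny83}. For systems with $k$ large singular values, $\Omega(k)$ matrix-vector products are needed even with randomization \cite{dlnr24}. Sharp bounds in terms of the condition number were obtained in \cite{dem26}; see also \cite{sha26}. These results count products rather than passes, and one pass can compute many products. The gap between the matrix-vector model and direct access is discussed in \cite[Section~2.4]{simons26}.

\textbf{Finite sums and distributed optimization.}
The closest earlier result is by Woodworth and Srebro \cite{ws16}, who separated deterministic from randomized finite-sum optimization under gradient and proximal oracles. The idea of putting the next link into components that were not recently accessed is theirs. Arjevani and Shamir \cite{as15} proved lower bounds on communication rounds under a structural assumption on the vectors that each machine can compute. These instances are hard because of the restriction on the algorithm: a component that is read in full exposes all of its links. Our contribution is to replace such restrictions by a bound on memory.

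\textbf{Streaming and communication.}
Deterministic and randomized streaming were separated for frequency moments in \cite{ams99}. The total communication needed to solve linear systems exactly is studied in \cite{vww20}. Frequent Directions \cite{lib13} is a deterministic one-pass sketch, whose error depends on the Frobenius norm of the tail of the spectrum. To our knowledge, no previous work bounds from below the passes of unrestricted deterministic solvers in terms of the number of large singular values. Our change of measure is related to pointer chasing \cite{nw93} and to the lautum information of Palomar and Verd\'u \cite{pv08}.

\textbf{Block Krylov methods.}
The algorithms in Section~\ref{s:upper} are included to show that the lower bound is tight, and they use known ideas. Random starting blocks are from \cite{hmt11,mm15}, and were used for linear systems in \cite{chlz25}. Collecting the dominant directions of each block is familiar from domain decomposition \cite{geneo14}.

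\section{Preliminaries}

\paragraph{Problem setup and notation.}
We write $\|\cdot\|$ for the Euclidean and operator norms, and $\sigma_1\ge\dots\ge\sigma_n$ for the singular values of $A$. Logarithms are natural, and $\log_+=\max\{\log,0\}$. For $k\le n/2$, let $\cM(n,k)$ be the set of pairs $(A,b)$ with integer entries of magnitude at most $n^2$, such that $A$ is nonsingular and $\sigma_{k+1}\le20\,\sigma_n$. A vector $\tilde x$ is an \emph{$\epsilon$-solution} if $\|A\tilde x-b\|\le\epsilon\|b\|$.

\begin{definition}[Block algorithm]
Split the rows of $A$ into $p$ consecutive blocks $A_1,\dots,A_p$, each with $\lfloor n/p\rfloor$ or $\lceil n/p\rceil$ rows. For simplicity, $p$ is a multiple of $8$. A deterministic \emph{$S$-bit block algorithm} knows $b$ and keeps a state in $\{0,1\}^S$. In each step, it chooses a block $A_i$ as a function of the state and the step number. It then replaces the state by an arbitrary function of the state, the step number and $A_i$. Its output $\tilde x\in\R^n$ is a function of the final state. We count $Q$ steps as $Q/p$ passes. A randomized algorithm is a distribution over deterministic ones.
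\end{definition}

A streaming algorithm with $S$ bits of memory is a block algorithm for every $p$.

\paragraph{Gaussian concentration.}
We write $\gamma$ for the standard Gaussian measure on whichever space is under discussion. The following facts are standard; see \cite{blm13,ds01}.

\begin{lemma}\label{l:gauss}
If $f$ is $1$-Lipschitz and $g\sim\gamma$, then $\mathrm{Var}f(g)\le1$ and $\Pr\{f(g)\ge\E f(g)+t\}\le e^{-t^2/2}$. If $G\sim\gamma$ is an $a\times d$ matrix with $a\ge d$, then each of the events $\|G\|>\sqrt a+\sqrt d+t$ and $\sigma_d(G)<\sqrt a-\sqrt d-t$ has probability at most $e^{-t^2/2}$.
\end{lemma}

\paragraph{Relative entropy.}
The relative entropy $\KL(\mu\|\nu)$ is jointly convex, and does not increase when the same map is applied to both arguments. If $\nu$ is a product measure, then $\KL(\mu\|\nu)$ is at least the sum of the relative entropies of the marginals. For an event $\cC$, we have $\KL(\nu(\cdot\mid\cC)\|\nu)=\log(1/\nu(\cC))$. Applying the indicator map of an event $\cB$ gives
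\begin{equation}\label{e:dp}
\KL(\mu\|\nu)\ge\mu(\cB)\log\frac1{\nu(\cB)}-\log2 .
\end{equation}

\begin{lemma}[Transportation inequality, \cite{tal96}]\label{l:t2}
For every probability measure $\nu$ on $\R^d$, there is a coupling of $y\sim\nu$ and $y'\sim\gamma$ with $\E\|y-y'\|^2\le2\,\KL(\nu\|\gamma)$.
\end{lemma}

\paragraph{Mehler kernel.}
For $R=\mathrm{diag}(r_1,\dots,r_d)$ with $|r_j|<1$, define
\[
\Lambda_R(y,w)=\prod_{j=1}^d\frac1{\sqrt{1-r_j^2}}\exp\Big(\frac{2r_jy_jw_j-r_j^2(y_j^2+w_j^2)}{2(1-r_j^2)}\Big).
\]
As a function of $y$, this is the density of $N(Rw,I-R^2)$ with respect to $\gamma$. It is positive, and symmetric in $y$ and $w$.

\paragraph{Chebyshev polynomials.}
For $0<a\le a'$ and $r\ge1$, there is a polynomial $f$ of degree at most $r$ with
\begin{equation}\label{e:cheb}
f(0)=1,\qquad |f|\le2\exp\big(-2r\sqrt{a/a'}\big)\quad\text{on }[a,a'].
\end{equation}

\section{Main Theorems and the Hard Distribution}

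\subsection{Lower and Upper Bounds}

\begin{theorem}[Lower bound]\label{t:lower}
There is an absolute constant $C$ with the following property. Let
\begin{equation}\label{e:hyp}
k\ge3,\qquad p\ge Ck^2,\qquad n\le S\le\frac{n^2}{Ck^6p}.
\end{equation}
For every randomized $S$-bit block algorithm that makes at most $k/32$ passes, there is $(A,b)\in\cM(n,k)$ on which it fails to output a $\frac1{100}$-solution with probability at least $\exp(-Ck^5pS/n)$. In particular, no such deterministic algorithm is correct on all of $\cM(n,k)$.
\end{theorem}

\begin{theorem}[Upper bounds]\label{t:upper}
Let $n\ge16$, $k\ge1$ and $0<\epsilon<1/2$. There are block algorithms that find an $\epsilon$-solution for every input in $\cM(n,k)$:
\begin{enumerate}
\item[(a)] deterministically, in $r=k+O(\log1/\epsilon)$ passes with $O(nr^2\log n)$ bits;
\item[(b)] deterministically, in $r=O(\sqrt p\log(n/\epsilon))$ passes with $O(npkr^2\log n)$ bits;
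\item[(c)] with probability $1-2e^{-g/32}$, in $r=O(\log(n/\epsilon))$ passes with $O(ngr^2\log n)$ bits, for any $4k\le g\le n$.
\end{enumerate}
The algorithms in (a) and (c) are streaming algorithms. The one in (b) becomes a streaming algorithm with $O(n^2\log(n)/p)$ additional bits.
\end{theorem}

\begin{corollary}[Streaming]\label{c:stream}
There is a constant $c>0$ such that, for $k\ge3$ and $n\le S\le cn^2/k^8$, every deterministic streaming algorithm with $S$ bits that finds $\frac1{100}$-solutions on $\cM(n,k)$ makes more than $k/32$ passes. With $O(nk^2\log n)$ bits, $k+O(1)$ passes suffice.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:lower} with $p=8\lceil Ck^2/8\rceil$, and Theorem~\ref{t:upper}(a).
\end{proof}

\begin{corollary}[Block access]\label{c:block}
There are constants $c,C'>0$ such that the following holds when $C'nk^5\log^3n\le S\le cn^2/(k^6p)$, and $k,p\ge C'$. The least number of passes in which a deterministic $S$-bit block algorithm finds $\frac1{100}$-solutions on $\cM(n,k)$ is $\Omega(\min\{k,\sqrt p\})$ and $O(\min\{k,\sqrt p\log n\})$.
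\end{corollary}

\begin{proof}
For the lower bound, apply Theorem~\ref{t:lower} with $k'=\min\{k,\lfloor\sqrt{p/C}\rfloor\}$, noting that $\cM(n,k')\subseteq\cM(n,k)$. For the upper bound, use Theorem~\ref{t:upper}(a) if $k\le\sqrt p\log n$, and Theorem~\ref{t:upper}(b) otherwise. In the second case $p\le k^2$, so the state fits in $S$ bits.
\end{proof}

\subsection{The Hard Distribution}\label{s:hard}

From now until Section~\ref{s:upper}, we assume \eqref{e:hyp} with $C$ sufficiently large. Set
\[
\ell=\Big\lfloor\frac{k-1}2\Big\rfloor,\quad L=2\ell+1,\quad q=\frac p4,\quad h=\Big\lfloor\frac n{pL}\Big\rfloor,\quad m=ph,\quad\lambda=2^{16},\quad\beta=400\lambda\ell,\quad\rho=\frac\beta{\sqrt q}.
\]
Since \eqref{e:hyp} implies $n/p\ge Ck^6$, we have
\begin{equation}\label{e:par}
\frac k4\le\ell\le\frac k2,\qquad L\le k,\qquad\rho\le\frac12,\qquad h\ge\max\Big\{4,\ L,\ \frac n{2pk}\Big\},\qquad m\ge\frac n{2k}.
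\end{equation}

\paragraph{Layers.}
In each block, set aside $L$ disjoint groups of $h$ indices, numbered $0,\dots,2\ell$. \emph{Layer $t$} is the union of the groups with number $t$, so it has $m$ indices. We use the same layers for rows and columns, and identify a vector on a layer with its extension by zeros to $\R^n$.

\paragraph{The chain.}
Let $J$ be the skew-symmetric tridiagonal matrix indexed by $0,\dots,2\ell$, with $J_{0,1}=1/\sqrt\ell$ and $J_{t,t+1}=1$ for $1\le t<2\ell$. Let $v_0$ be the all-ones vector on layer $0$. For $t\ge1$, let $v_t$ be a standard Gaussian vector on layer $t$. Write $v_{t,i}$ for the part of $v_t$ in block $i$, and put $u_{t,i}=v_{t,i}/\|v_{t,i}\|$. Let $I_0=\{1,\dots,q\}$, and for $t\ge1$ let $I_t$ be a uniformly random $q$-subset of the blocks. All these choices are independent. Define the unit vectors
\[
u_t=\frac1{\sqrt q}\sum_{i\in I_t}u_{t,i}.
\]

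\paragraph{The matrix.}
We define a random $n\times n$ matrix $X$, whose entries vanish unless the row and the column lie in adjacent layers. Let $X_{t,i}$ be its submatrix with the $h$ rows of layer $t$ in block $i$, and with the columns of the one or two layers adjacent to $t$. Let $w_t$ be the concatenation of the vectors $v_s$ on these adjacent layers. Let $R_t$ be the diagonal matrix equal to $\rho J_{ts}$ on each adjacent layer $s$.

Given $v=(v_t)_t$ and $(I_t)_t$, the submatrices $X_{t,i}$ are independent. If $i\notin I_t$, then $X_{t,i}\sim\gamma$. If $i\in I_t$, then the density of $X_{t,i}$ with respect to $\gamma$ is
\begin{equation}\label{e:link}
\Lambda_{t,i}=\Lambda_{R_t}\big(X_{t,i}^\top u_{t,i},\,w_t\big).
\end{equation}
In words, the vector $X_{t,i}^\top u_{t,i}$ is drawn from $N(R_tw_t,I-R_t^2)$, and the rest of $X_{t,i}$ is left standard Gaussian. We call this \emph{planting link $t$ in block $i$}. Finally, let
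\[
A=\mathrm{round}\big(n(\lambda I+X/\sqrt m)\big),\qquad b=\sqrt{qh}\,u_0,
\]
where each entry is rounded to the nearest integer. The vector $b$ is a fixed $0/1$ vector. We denote this distribution by $\PP$. It does not depend on the algorithm. On inputs outside $\cM(n,k)$, we extend the functions that define the algorithm arbitrarily.

\section{Overview of the Analysis}

The proof of Theorem~\ref{t:lower} turns on the event that the output is nearly orthogonal to the second half of the chain:
\[
\cB=\Big\{\frac1m\sum_{t>\ell}\langle v_t,\tilde x\rangle^2\le\frac{\|\tilde x\|^2}{300^2}\Big\}.
\]

\subsection{Solutions Reach the End of the Chain}

We first show that, on all but an exponentially small part of the distribution, the event $\cB$ forces an error. The proof is in Section~\ref{s:chain}.

\begin{lemma}[Chain]\label{l:chain}
There is an event $\cG$ with $\PP(\cG^c)\le5ke^{-m/250}$, on which $(A,b)\in\cM(n,k)$ and every $\frac1{100}$-solution $\tilde x$ violates the inequality defining $\cB$.
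\end{lemma}

\subsection{The Cost of Planting a Link}

Suppose that what the algorithm has learned about a submatrix is described by a distribution $\mu$. Planting a link multiplies $\mu$ by the density \eqref{e:link}, and the result must be renormalized by a factor $Z$. The next lemma, proved in Section~\ref{s:plant}, says that $Z$ is not too small when the link is independent of $\mu$.

\begin{lemma}[Planting]\label{l:plant}
Let $\mu$ be a distribution on $\R^{h\times d}$, and let $R$ be a $d\times d$ diagonal matrix with $\|R\|\le\rho\le1/2$. Let $u$ be uniform on the unit sphere of $\R^h$, and let $w\sim\gamma$ in $\R^d$ be independent of $u$. Then $Z=\int\Lambda_R(Y^\top u,w)\,d\mu(Y)$ satisfies
\[
\E\log_+\frac1Z\le1+\frac{2\rho^2}h\,\KL(\mu\|\gamma).
\]
\end{lemma}

\subsection{Planting the Chain Lazily}

In Section~\ref{s:lazy} we apply Lemma~\ref{l:plant} to the links one after another, during the execution of the algorithm. This gives the following.

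\begin{lemma}[Lazy planting]\label{l:lazy}
There is an absolute constant $C_1\ge1$, independent of $C$, such that the output of every deterministic $S$-bit block algorithm with at most $\ell p/8$ steps satisfies
\[
\PP(\cB)\ge\exp\big(-C_1k^5pS/n\big).
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{t:lower}}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Put $\xi=k^5pS/n\ge1$. By \eqref{e:hyp} and \eqref{e:par}, we have $\xi\le n/(Ck)\le2m/C$. Taking $C\ge1000\,C_1$ gives $e^{-C_1\xi}\ge e^{-m/500}$. Since $m\ge p\ge Ck^2$, for large $C$ we also have $5ke^{-m/250}\le\frac12e^{-m/500}$.

An algorithm with at most $k/32$ passes makes at most $\ell p/8$ steps. Fix its random choices. By Lemmas~\ref{l:chain} and \ref{l:lazy},
\[
\PP(\cB\cap\cG)\ge e^{-C_1\xi}-5ke^{-m/250}\ge\tfrac12e^{-C_1\xi}\ge e^{-C\xi}.
\]
On $\cB\cap\cG$, the input is in $\cM(n,k)$ and the output is not a $\frac1{100}$-solution. Averaging over the random choices of the algorithm yields an input in $\cM(n,k)$ with failure probability at least $e^{-C\xi}$.
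\end{proof}

\section{Solutions Reach the End of the Chain}\label{s:chain}

\subsection{Signal and Noise}

Let $U=[u_0,\dots,u_{2\ell}]$ and $V=[v_0,\dots,v_{2\ell}]/\sqrt m$. The layers are disjoint, so $U$ has orthonormal columns, $V$ has orthogonal columns, and $D=V^\top U$ is diagonal, with entries
\[
d_t=\frac1{\sqrt{mq}}\sum_{i\in I_t}\|v_{t,i}\|.
\]
For adjacent layers $t$ and $s$, the corresponding $m\times m$ submatrix of $X$ can be written as
\[
\beta J_{ts}\,u_tv_s^\top+K_{ts}G_{ts},\qquad K_{ts}=I-\Big(1-\sqrt{1-\rho^2J_{ts}^2}\Big)\sum_{i\in I_t}u_{t,i}u_{t,i}^\top,
\]
where $G_{ts}$ is standard Gaussian and $\|K_{ts}\|\le1$. Let $\cG$ be the event that, for all $t$ and all adjacent $s$,
\[
\tfrac13\le d_t\le\tfrac23,\qquad\|v_t\|\le2\sqrt m,\qquad\|G_{ts}\|\le3\sqrt m .
\]

We have $d_0=1/2$ and $\|v_0\|=\sqrt m$. For $t\ge1$, condition on $I_t$. Then $\sqrt m\,d_t$ is a $1$-Lipschitz function of $v_t$. Also $\sqrt{h-1}\le\E\|v_{t,i}\|\le\sqrt h$ by the variance bound in Lemma~\ref{l:gauss}. As $m=4qh$ and $h\ge4$, this gives $\sqrt3/4\le\E d_t\le1/2$. Hence $d_t\notin[\frac13,\frac23]$ has probability at most $2e^{-m/250}$. Each of the remaining conditions fails with probability at most $e^{-m/2}$. A union bound gives $\PP(\cG^c)\le5ke^{-m/250}$.

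For the rest of this section, assume $\cG$. The matrices $K_{ts}G_{ts}/\sqrt m$ lie on two block diagonals, so together they have norm at most $6$. Rounding changes $A/n$ by at most $1/2$ in norm. Therefore
\begin{equation}\label{e:split}
A/n=A_0+E,\qquad A_0=\lambda I+\beta UJV^\top,\qquad\|E\|\le7,\qquad\|V\|\le2 .
\end{equation}

\subsection{Singular Values}

The matrix $UJV^\top$ is not skew-symmetric, because $U\ne V$. It is enough that $V^\top U$ is diagonal and well conditioned.

\begin{lemma}\label{l:inv}
For all $x\in\R^n$, we have $\lambda\|V^\top x\|\le3\|A_0x\|$ and $\lambda\|x\|\le16\|A_0x\|$.
\end{lemma}

\begin{proof}
Put $y=A_0x$ and $a=V^\top x$. Then
\begin{equation}\label{e:small}
V^\top y=\lambda a+\beta DJa .
\end{equation}
Multiply by $a^\top D^{-1}$ and use $a^\top Ja=0$. By Cauchy--Schwarz, $\lambda\|D^{-1/2}a\|\le\|D^{-1/2}V^\top y\|$. Since $D$ has condition number at most $2$, we get $\lambda\|a\|\le2\sqrt2\|y\|\le3\|y\|$. Now \eqref{e:small} gives $\|\beta Ja\|\le\|D^{-1}\|(\|V^\top y\|+\lambda\|a\|)\le15\|y\|$. The second claim follows from $\lambda x=y-\beta UJa$.
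\end{proof}

By \eqref{e:split} and Lemma~\ref{l:inv}, and since $UJV^\top$ has rank at most $k$,
\begin{equation}\label{e:sv}
\sigma_n(A/n)\ge\lambda/16-7=4089,\qquad\sigma_{k+1}(A/n)\le\lambda+7\le20\cdot4089 .
\end{equation}
Moreover, $\|A\|\le n(\lambda+7+4\beta)\le n^2$, because $\|J\|\le2$, $4\beta\le\sqrt p\le\sqrt n$, and $n\ge C$ is large. Thus $(A,b)\in\cM(n,k)$.

\subsection{Proof of Lemma~\ref{l:chain}}

\begin{proof}[Proof of Lemma~\ref{l:chain}]
It remains to prove the claim about solutions. We first construct an approximate solution. Let $z\in\R^L$ have $z_0=1$, $z_t=1/\sqrt\ell$ for even $t\ge2$, and $z_t=0$ for odd $t$. Then $Jz=0$ and $\|z\|^2=2$. Put
\[
\alpha=\frac1{z^\top D^{-1}z}\in\Big[\frac16,\frac13\Big],\qquad g=e_0-\alpha D^{-1}z .
\]
The vector $g$ is supported on even indices, is orthogonal to $z$, and has $|g_t|\le1/\sqrt\ell$ for $t\ge2$. Define $y_t=-\sum_{s>t}g_s$ for odd $t$, and $y_t=0$ for even $t$. Then $\|y\|\le\ell$ and $Jy=g$. Indeed, the odd rows vanish on both sides, the even rows $t\ge2$ telescope, and row $0$ is the identity $z^\top g=0$. Now let
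\[
x_0=UD^{-1}\Big(\frac\alpha\lambda z+\frac1\beta y\Big),\qquad\text{so that}\qquad V^\top x_0=\frac\alpha\lambda z+\frac1\beta y .
\]
Then $A_0x_0=U(\alpha D^{-1}z+g)+\frac\lambda\beta UD^{-1}y=u_0+\frac\lambda\beta UD^{-1}y$, and hence
\[
\|A_0x_0-u_0\|\le3\lambda\ell/\beta=0.0075 .
\]

Let $\tilde x$ be a $\frac1{100}$-solution and put $x=n\tilde x/\|b\|$. Then $\|(A_0+E)x-u_0\|\le0.01$. By \eqref{e:sv}, we have $\lambda\|x\|\le17$, and so $\|Ex\|\le0.002$. It follows that $\|A_0(x-x_0)\|\le0.02$. Lemma~\ref{l:inv} now gives $\lambda\|V^\top(x-x_0)\|\le0.06$.

There are at least $\ell/2$ even indices $t>\ell$, and at each of them $\lambda(V^\top x_0)_t=\alpha/\sqrt\ell$. Therefore
\[
\lambda\Big(\frac1m\sum_{t>\ell}\langle v_t,x\rangle^2\Big)^{1/2}\ge\frac1{6\sqrt2}-0.06>\frac{17}{300}\ge\frac{\lambda\|x\|}{300}.
\]
This inequality is invariant under scaling, so it holds for $\tilde x$ as well.
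\end{proof}

\begin{remark}
For these instances, choosing the blocks at random is the only randomness that is needed. On $\cG$, each block of $A/n$ has norm at most $\lambda+7+4\rho\le\lambda+9\le17\sigma_n(A/n)$. Take a uniformly random block $i$ and update $x\leftarrow x-(n(\lambda+9))^{-2}A_i^\top(A_ix-b_i)$. This multiplies the expected squared error by at most $1-1/(289p)$. Since $A$ has condition number $O(k)$, this method reaches constant accuracy in $O(\log k)$ passes, in exact arithmetic, while storing a single vector.
\end{remark}

\section{The Cost of Planting a Link}\label{s:plant}

We first treat a fixed direction $u$, and then average over $u$. The convexity step below is the usual one behind entropy--cost inequalities for the Ornstein--Uhlenbeck semigroup. We use it with the Gaussian as the first argument of the relative entropy.

\begin{lemma}\label{l:rev}
Let $\nu$ be a distribution on $\R^d$, let $R$ be diagonal with $\|R\|\le\rho\le1/2$, and put $Z(w)=\int\Lambda_R(y,w)\,d\nu(y)$. For $w\sim\gamma$, we have $\E\log_+(1/Z(w))\le1+2\rho^2\,\KL(\nu\|\gamma)$.
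\end{lemma}

\begin{proof}
Let $P_y=N(Ry,I-R^2)$. By the symmetry of $\Lambda_R$, the function $Z$ is the density of the mixture $\int P_y\,d\nu(y)$ with respect to $\gamma$. In particular, $\E Z(w)=1$. Also $\int P_{y'}\,d\gamma(y')=\gamma$. Couple $y\sim\nu$ and $y'\sim\gamma$ as in Lemma~\ref{l:t2}. By joint convexity,
\begin{align*}
\E\log\frac1{Z(w)}&=\KL\Big(\int P_{y'}\,d\gamma\,\Big\|\int P_y\,d\nu\Big)\le\E\,\KL(P_{y'}\|P_y)\\
&\le\frac{\rho^2}{2(1-\rho^2)}\,\E\|y-y'\|^2\le2\rho^2\,\KL(\nu\|\gamma).
\end{align*}
Finally, $\log_+(1/Z)=\log(1/Z)+\log_+Z\le\log(1/Z)+Z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:plant}]
Let $\nu_u$ be the law of $Y^\top u$ for $Y\sim\mu$. If $o_1,\dots,o_h$ is an orthonormal basis of $\R^h$ and $Y\sim\gamma$, then the vectors $Y^\top o_j$ are independent standard Gaussians. Hence
\[
\sum_{j=1}^h\KL(\nu_{o_j}\|\gamma)\le\KL(\mu\|\gamma).
\]
Averaging over a uniformly random basis gives $\E_u\KL(\nu_u\|\gamma)\le\KL(\mu\|\gamma)/h$. Now apply Lemma~\ref{l:rev} to $\nu_u$ and average over $u$.
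\end{proof}

\section{Planting the Chain Lazily}\label{s:lazy}

Fix a deterministic algorithm. By adding idle steps, we may assume that it makes exactly $Q=\ell p/8$ steps. Its \emph{transcript} $\pi$ is the sequence of its states. The transcript determines which blocks are read, as well as the output.

\subsection{The Lazy Experiment}

Let $X_i=(X_{t,i})_t$ be the random entries of block $i$, so that $A_i$ is a function of $X_i$. The experiment keeps track of two objects for each block. The first is the set $\cC_i$ of all values of $X_i$ for which every past read of block $i$ would have produced the recorded state. The second is the measure $\nu_i$ whose density with respect to $\gamma$ is the product of $\Lambda_{t,i}$ over the links planted in block $i$ so far. Different links involve disjoint entries, so $\nu_i$ is a probability measure. We write
\[
W_i=\nu_i(\cC_i),\qquad\mu_i=\nu_i(\cdot\mid\cC_i).
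\]
Initially $\nu_i=\gamma$ and $W_i=1$.

\begin{algorithm}[ht]
\caption{The lazy experiment (used only in the analysis).}\label{a:lazy}
\begin{algorithmic}[1]
\State Draw $v$ as in Section~\ref{s:hard}.
\For{stage $t=0,1,\dots,2\ell$}
\State Let $I_t$ be the first $q$ blocks that were neither planted nor read in stages $t-2$ and $t-1$.
\State For each $i\in I_t$, let $Z_{t,i}=\int\Lambda_{t,i}\,d\mu_i$, and multiply the density of $\nu_i$ by $\Lambda_{t,i}$.
\If{$t<\ell$}
\For{each of the next $p/8$ steps of the algorithm}
\State Let $i$ be the block that it reads, and draw a fresh $X_i\sim\mu_i$.
\State Record the resulting state, update $\cC_i$, and discard $X_i$.
\EndFor
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

Line 3 excludes at most $2q+2(p/8)=3p/4$ blocks, so $I_t$ is well defined, and $I_0=\{1,\dots,q\}$. Planting multiplies $W_i$ by $Z_{t,i}>0$. A read multiplies $W_i$ by the conditional probability of the state that was recorded. In particular, $0<W_i\le1$ throughout.

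Let $\QQ$ be the law of $(v,(I_t)_t,\pi)$ in Algorithm~\ref{a:lazy}. In this section, $\PP$ also denotes the law of the same triple when the algorithm runs on the hard distribution. Link $t$ involves only $v_{t-1},v_t,v_{t+1}$. Hence, under $\QQ$,
\begin{equation}\label{e:fresh}
\text{everything that happens before stage $t$ is independent of $(v_s)_{s>t}$.}
\end{equation}

\subsection{Comparison with the Hard Distribution}

Put $\Delta_t=\sum_{i\in I_t}\log_+(1/Z_{t,i})$ and $\Gamma=\sum_t\E_\QQ\Delta_t$.

\begin{lemma}\label{l:ratio}
$\KL(\QQ\|\PP)\le Lp+\Gamma$.
\end{lemma}

\begin{proof}
Fix $v$ and a transcript $\pi$ that has positive probability under $\QQ$ given $v$. The transcript determines the sets $I_t$ through line 3. Multiplying together all the changes of the numbers $W_i$, we find that their final values satisfy
\[
\prod_iW_i=\QQ(\pi\mid v)\prod_t\prod_{i\in I_t}Z_{t,i}.
\]
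Under $\PP$, the sets $I_1,\dots,I_{2\ell}$ take these values with probability $\binom pq^{-2\ell}$. Given $v$ and these sets, the blocks $X_i$ are independent, and their laws are the final measures $\nu_i$. The algorithm produces $\pi$ if and only if each $X_i$ lies in the final set $\cC_i$. Therefore
\[
\PP\big((I_t)_t,\pi\mid v\big)=\binom pq^{-2\ell}\prod_iW_i .
\]
The law of $v$ is the same under $\PP$ and $\QQ$. Thus $\log\frac{d\QQ}{d\PP}\le Lp+\sum_t\Delta_t$ holds $\QQ$-almost surely, and we take expectations.
\end{proof}

\begin{lemma}\label{l:gamma}
$\Gamma\le2Lp+4L\rho^2QS/h$.
\end{lemma}

\begin{proof}
All expectations are under $\QQ$. Let $\Phi_t$ be the value of $\sum_i\log(1/W_i)$ at the start of stage $t$. A read increases this sum in expectation by the conditional entropy of the new state, which is at most $S$. Planting link $s$ increases it by at most $\Delta_s$. Hence
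\begin{equation}\label{e:phi}
\E\Phi_t\le QS+\sum_{s<t}\E\Delta_s .
\end{equation}

For $t\le1$, the blocks in $I_t$ have never been planted or read, so $Z_{t,i}=1$ and $\Delta_t=0$. Let $t\ge2$. For \emph{every} block $i$, let $\mu_i^*$ and $W_i^*$ be the values of $\mu_i$ and $W_i$ at the start of stage $t-2$, and put $Z_i^*=\int\Lambda_{t,i}\,d\mu_i^*$. A block in $I_t$ is untouched in stages $t-2$ and $t-1$, so $Z_{t,i}=Z_i^*$ for $i\in I_t$. Consequently
\[
\Delta_t\le\sum_{i=1}^p\log_+(1/Z_i^*).
\]
This step removes the dependence on the adaptively chosen set $I_t$.

Condition on everything before stage $t-2$. This fixes $\mu_i^*$. By \eqref{e:fresh}, the vector $u_{t,i}$ is still uniform on the unit sphere of $\R^h$, and $w_t$ is still a standard Gaussian vector independent of it. At that time link $t$ has not been planted, so the marginal of $X_{t,i}$ under $\nu_i$ is $\gamma$. The marginal of $X_{t,i}$ under $\mu_i^*$ therefore has relative entropy at most $\log(1/W_i^*)$ with respect to $\gamma$. Applying Lemma~\ref{l:plant} to this marginal and summing over $i$ gives
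\[
\E\Delta_t\le p+\frac{2\rho^2}h\,\E\Phi_{t-2}.
\]
By \eqref{e:phi} and induction on $t$, all these expectations are finite. Summing over $t$,
\[
\Gamma\le Lp+\frac{2L\rho^2}h(QS+\Gamma).
\]
By \eqref{e:par}, we have $2L\rho^2/h\le1/2$, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{l:lazy}}

\begin{proof}[Proof of Lemma~\ref{l:lazy}]
The transcript is complete before stage $\ell$. By \eqref{e:fresh}, under $\QQ$ the output $\tilde x$ is independent of $(v_t)_{t>\ell}$. These vectors are standard Gaussians on disjoint layers, so
\[
\E_\QQ\Big[\frac1m\sum_{t>\ell}\langle v_t,\tilde x\rangle^2\,\Big|\,\tilde x\Big]\le\frac{\|\tilde x\|^2}m .
\]
Markov's inequality gives $\QQ(\cB)\ge1-300^2/m\ge1/2$.

Next, substitute $L\le k$, $Q\le kp/16$, $\rho^2=4\beta^2/p$ and $1/h\le2pk/n$ into Lemmas~\ref{l:ratio} and \ref{l:gamma}. Using also $\beta\le200\lambda k$ and $S\ge n$, we obtain
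\[
\KL(\QQ\|\PP)\le3kp+2k^3\beta^2\,\frac{pS}n\le\big(3+8\cdot10^4\lambda^2\big)\frac{k^5pS}n .
\]
By \eqref{e:dp}, we have $\log(1/\PP(\cB))\le2\,\KL(\QQ\|\PP)+2\log2$. Since $k^5pS/n\ge1$, this proves the lemma.
\end{proof}

\section{Matching Algorithms}\label{s:upper}

In this section we prove Theorem~\ref{t:upper}. Let $(A,b)\in\cM(n,k)$, $H=A^\top A$ and $x^*=A^{-1}b$. We have $\sigma_1\le n^3$. We also have $\sigma_1^k\sigma_{k+1}^{n-k}\ge|\det A|\ge1$, so $\sigma_{k+1}\ge n^{-3}$.

All three algorithms are instances of Algorithm~\ref{a:krylov}. They differ in the starting matrix $G\in\mathbb Z^{n\times g}$, whose entries have $O(\log n)$ bits.

\begin{algorithm}[ht]
\caption{Block Krylov solver of depth $r$.}\label{a:krylov}
\begin{algorithmic}[1]
\State In one pass, compute $A^\top b$ and the starting matrix $G$. Set $Y_0=[A^\top b,\ G]$.
\For{$j=0,\dots,r$}
\State In one pass, compute $Y_{j+1}=\sum_iA_i^\top A_iY_j$ exactly.
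\EndFor
\State \Return the minimizer of $x^\top Hx-2b^\top Ax$ over $\cK=\mathrm{range}[Y_0,\dots,Y_r]$.
\end{algorithmic}
\end{algorithm}

The output minimizes $\|Ax-b\|$ over $\cK$, and it is determined by $Y_0,\dots,Y_{r+1}$. These matrices have integer entries with $O(r\log n)$ bits. So the algorithm makes $r+2$ passes and uses $O(n(g+1)r^2\log n)$ bits. Line 3 can be carried out one row at a time.

If $f$ is a polynomial of degree at most $r$ with $f(0)=1$, and $y\in\R^g$, then $x^*-f(H)(x^*-Gy)\in\cK$. The output therefore satisfies
\begin{equation}\label{e:res}
\|A\tilde x-b\|\le\|Af(H)(x^*-Gy)\| .
\end{equation}

\begin{lemma}\label{l:krylov}
Let $\theta\ge\sigma_n$ and $0<\eta\le1$. Let the columns of $F$ be the right singular vectors of $A$ with singular values above $\theta$. Suppose that $G\ne0$ and $\|G^\top x\|\ge\eta\|G\|\|x\|$ for all $x\in\mathrm{range}(F)$. Then Algorithm~\ref{a:krylov} returns an $\epsilon$-solution whenever $r\ge\frac\theta{\sigma_n}\log\frac{4\theta}{\epsilon\eta\sigma_n}$.
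\end{lemma}

\begin{proof}
Take $y=(F^\top G)^\dagger F^\top x^*$, or $y=0$ if $F$ is empty. Then $z=x^*-Gy$ satisfies $F^\top z=0$ and $\|z\|\le2\|b\|/(\eta\sigma_n)$. Let $f$ be given by \eqref{e:cheb} for the interval $[\sigma_n^2,\theta^2]$. The right-hand side of \eqref{e:res} is at most $2\theta e^{-2r\sigma_n/\theta}\|z\|\le\epsilon\|b\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
(a) Let $G$ be empty, which gives CG on the normal equations. Take $f(s)=f_0(s)\prod_{j\le k}(1-s/\sigma_j^2)$, where $f_0$ is the polynomial of degree $r-k$ from \eqref{e:cheb} for $[\sigma_n^2,\sigma_{k+1}^2]$. The product vanishes at the top $k$ eigenvalues of $H$, and lies in $[0,1]$ at the others. So \eqref{e:res} is at most $40e^{-(r-k)/10}\|b\|$.

(b) In the first pass, compute for each block an $n\times k$ matrix $M_i$ of top right singular vectors of $A_i$. Let $M=[M_1,\dots,M_p]$ and $G=\mathrm{round}(n^8M)$. Since $\sigma_j(A_i)\le\sigma_j$ for all $j$, every unit vector $x$ satisfies
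\[
\|Ax\|^2=\sum_i\|A_ix\|^2\le\sigma_1^2\|M^\top x\|^2+p\,\sigma_{k+1}^2 .
\]
Take $\theta=2\sqrt p\,\sigma_{k+1}\le40\sqrt p\,\sigma_n$. A unit vector $x\in\mathrm{range}(F)$ has $\|Ax\|\ge\theta$, and hence $\|M^\top x\|\ge\sigma_{k+1}/\sigma_1\ge n^{-6}$. The rounding error has norm at most $n^{3/2}/2$, so $\|G^\top x\|\ge n^2/2$ and $\|G\|\le2n^9$. Lemma~\ref{l:krylov} applies with $\eta=n^{-7}/4$. A streaming algorithm can do the same by storing one block at a time.

(c) Let $G=\mathrm{round}(nG_0)$, where $G_0$ is an $n\times g$ standard Gaussian matrix, and abort if $\|G_0\|>3\sqrt n$. Take $\theta=\sigma_{k+1}$, so that $F$ has at most $k\le g/4$ columns. By Lemma~\ref{l:gauss}, with probability at least $1-2e^{-g/32}$, we do not abort and $\|G_0^\top x\|\ge\sqrt g/4$ for all unit vectors $x\in\mathrm{range}(F)$. The rounding error has norm at most $\sqrt{ng}/2$, so $\|G^\top x\|\ge n\sqrt g/8$ and $\|G\|\le4n^{3/2}$. Lemma~\ref{l:krylov} applies with $\eta=1/(32\sqrt n)$.
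\end{proof}

\begin{thebibliography}{DLNR24}
\small
\bibitem[A+26]{simons26} N.~Amsel et al. Linear systems and eigenvalue problems: open questions from a Simons workshop. arXiv:2602.05394, 2026.
\bibitem[AL86]{al86} O.~Axelsson and G.~Lindskog. On the rate of convergence of the preconditioned conjugate gradient method. \emph{Numer. Math.}, 1986.
\bibitem[AMS99]{ams99} N.~Alon, Y.~Matias, and M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.}, 1999.
\bibitem[AS15]{as15} Y.~Arjevani and O.~Shamir. Communication complexity of distributed convex learning and optimization. \emph{NeurIPS}, 2015.
\bibitem[BLM13]{blm13} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem[CHLZ25]{chlz25} T.~Chen, C.~Huber, E.~Lin, and H.~Zaid. Preconditioning without a preconditioner: faster ridge-regression and Gaussian sampling with randomized block Krylov subspace methods. Preprint, 2025.
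\bibitem[DEM26]{dem26} M.~Derezi\'nski, E.~N.~Epperly, and R.~A.~Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.
\bibitem[DLNR24]{dlnr24} M.~Derezi\'nski, D.~LeJeune, D.~Needell, and E.~Rebrova. Fine-grained analysis and faster algorithms for iteratively solving linear systems. Preprint, 2024.
\bibitem[DMY25]{dmy25} M.~Derezi\'nski, C.~Musco, and J.~Yang. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. \emph{SODA}, 2025.
\bibitem[DS01]{ds01} K.~R.~Davidson and S.~J.~Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, 2001.
\bibitem[DS25]{ds25} M.~Derezi\'nski and A.~Sidford. Approaching optimality for solving dense linear systems with low-rank structure. Preprint, 2025.
\bibitem[DY24]{dy24} M.~Derezi\'nski and J.~Yang. Solving dense linear systems faster than via preconditioning. \emph{STOC}, 2024.
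\bibitem[HMT11]{hmt11} N.~Halko, P.-G.~Martinsson, and J.~A.~Tropp. Finding structure with randomness. \emph{SIAM Review}, 2011.
\bibitem[HS52]{hs52} M.~R.~Hestenes and E.~Stiefel. Methods of conjugate gradients for solving linear systems. \emph{J. Res. Natl. Bur. Stand.}, 1952.
\bibitem[Lib13]{lib13} E.~Liberty. Simple and deterministic matrix sketching. \emph{KDD}, 2013.
\bibitem[MM15]{mm15} C.~Musco and C.~Musco. Randomized block Krylov methods for stronger and faster approximate singular value decomposition. \emph{NeurIPS}, 2015.
\bibitem[NW93]{nw93} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.}, 1993.
\bibitem[NY83]{ny83} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem[PV08]{pv08} D.~P.~Palomar and S.~Verd\'u. Lautum information. \emph{IEEE Trans. Inf. Theory}, 2008.
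\bibitem[S+14]{geneo14} N.~Spillane, V.~Dolean, P.~Hauret, F.~Nataf, C.~Pechstein, and R.~Scheichl. Abstract robust coarse spaces for systems of PDEs via generalized eigenproblems in the overlaps. \emph{Numer. Math.}, 2014.
\bibitem[Sha26]{sha26} O.~Shamir. A simple complexity lower bound for solving $Ax=b$. arXiv:2609.10874, 2026.
\bibitem[Tal96]{tal96} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.}, 1996.
\bibitem[VWW20]{vww20} S.~Vempala, R.~Wang, and D.~P.~Woodruff. The communication complexity of optimization. \emph{SODA}, 2020.
\bibitem[WS16]{ws16} B.~Woodworth and N.~Srebro. Tight complexity bounds for optimizing composite objectives. \emph{NeurIPS}, 2016.
\end{thebibliography}

\end{document}
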